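\documentclass{article}
\usepackage[margin=1truein]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\stab}{stab}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}

\title{A Proof of the Schrijver--Seymour Conjecture\\ on Group-Labeled Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the elements of a matroid be labeled by an abelian group $\Gamma$, and let the label of a basis be the sum of the labels of its elements.
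Write $S$ for the set of labels of bases and $H$ for the stabilizer of $S$.
Schrijver and Seymour (1990) conjectured that $|S|\ge |H|\bigl(\sum_{Q\in\Gamma/H} r_Q-r+1\bigr)$, where $r$ is the rank of the matroid and $r_Q$ is the rank of the set of elements with label in the coset $Q$.
This statement contains the addition theorems of Kneser and of DeVos, Goddyn, and Mohar.

In this paper, we prove the conjecture for all matroids and all abelian groups.
We obtain it as a special case of a stronger inequality, which compares the number of basis labels with the number of basis labels modulo a subgroup.
\end{abstract}

\section{Introduction}

Let $M$ be a matroid with finite ground set $E$ and rank function $\rho$, and let $\psi\colon E\to\Gamma$ be a labeling to an abelian group $\Gamma$.
The \emph{label} of a basis $B$ is $\psi(B)\coloneqq\sum_{e\in B}\psi(e)$, and we denote by $\psi(M)$ the set of labels of all bases.
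For $X\subseteq\Gamma$, let $E_X\coloneqq\psi^{-1}(X)$, and let $\stab(X)\coloneqq\{g\in\Gamma\mid g+X=X\}$ be the \emph{stabilizer} of $X$.
We abbreviate $E_{\{g\}}$ as $E_g$.

Many sets studied in additive combinatorics have the form $\psi(M)$.
A direct sum of rank-one matroids gives a sumset $A_1+\dots+A_r$, a uniform matroid gives the sums of $r$ terms of a sequence, and a graphic matroid gives the weights of the spanning trees of a graph.
In optimization, asking for a basis under a parity, congruency, or exact-weight constraint amounts to asking whether $\psi(M)$ contains a given element.

This paper is about the size of $\psi(M)$.
Schrijver and Seymour~\cite{SS90} proposed the following lower bound, which we state in the form used in~\cite{DGM09,GMOSY24}.

\begin{conjecture}[Schrijver and Seymour~\cite{SS90}]\label{conj:ss}
Let $M$ be a matroid with ground set $E$ and rank function $\rho$, let $\psi\colon E\to\Gamma$ be a labeling to an abelian group, and let $H\coloneqq\stab(\psi(M))$. Then,
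\[
|\psi(M)|\ge |H|\Biggl(\sum_{Q\in\Gamma/H}\rho(E_Q)-\rho(E)+1\Biggr).
\]
\end{conjecture}

For a direct sum of two rank-one matroids, this is Kneser's theorem~\cite{Kneser55}: $|A+B|\ge|A+H|+|B+H|-|H|$ with $H=\stab(A+B)$.
Conjecture~\ref{conj:ss} has also been proved when (i) $\Gamma$ has prime order, (ii) $\Gamma$ is cyclic and its order is a prime power or a product of two primes, or (iii) $M$ is a uniform matroid with parallel elements added.
Case (i) is due to Schrijver and Seymour~\cite{SS90} and extends the Cauchy--Davenport theorem.
Cases (ii) and (iii) are due to DeVos, Goddyn, and Mohar~\cite{DGM09}.
Case (iii), now called the DeVos--Goddyn--Mohar theorem, unifies a number of results on subsequence sums and zero-sum problems.

The conjecture has recently drawn attention through proximity problems.
Liu and Xu~\cite{LX24} showed that it implies the following for finite $\Gamma$: every attainable label is attained within $|\Gamma|-1$ exchanges of any given basis.
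H\"orsch, Imolay, Mizutani, Oki, and Schwarcz~\cite{HIMOS24} formulated a more general proximity conjecture, and Garamv\"olgyi, Mizutani, Oki, Schwarcz, and Yamaguchi~\cite{GMOSY24} verified it for sparse paving matroids and for at most four forbidden labels.
Liu, Oki, and Xu~\cite{LOX26} then proved the proximity conjecture in full, including its weighted version.
Their proof bypasses Conjecture~\ref{conj:ss}, which they leave open.
They use the Kemperman--Scherk theorem to obtain $|\psi(M)|\ge\sum_{g}\rho(E_g)-\rho(E)+1$ under the extra assumption that some label is attained by exactly one basis.

\paragraph{Our contributions.}
We prove the conjecture with no restriction on the matroid or on the group.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj:ss} is true.
\end{theorem}

In fact, we prove more.
For $X\subseteq\Gamma$ and a subgroup $K$, let $X/K$ denote the set of $K$-cosets that meet $X$.

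\begin{theorem}\label{thm:relative}
In the setting of Conjecture~\ref{conj:ss}, let $K$ be a subgroup of $\Gamma$ with $K\cap H=\{0\}$. Then,
\[
|\psi(M)|-|\psi(M)/K|\ \ge\ \sum_{g\in\Gamma}\rho(E_g)-\sum_{Q\in\Gamma/K}\rho(E_Q).
\]
\end{theorem}

When $H$ is trivial, the choice $K=\Gamma$ gives Conjecture~\ref{conj:ss}.
Other choices show that any surplus of basis labels over the rank bound in a quotient of $\Gamma$ is also present in $\Gamma$.

The natural approach to Conjecture~\ref{conj:ss} is to contract an element and apply Kneser's theorem.
The obstacle is that contraction creates stabilizers.
Even when $\psi(M)$ has trivial stabilizer, every set $\psi(M/p)$ may have a nontrivial stabilizer $H_p$, and these subgroups may differ for different $p$ (Example~\ref{ex:pg}).
We therefore prove, by induction, an inequality for the single-element contractions of $M$ that holds whatever their stabilizers are (Theorem~\ref{thm:contraction}).
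Its proof moves from one contracted element to another, each time intersecting the current subgroup with a new stabilizer $H_p$, until the subgroup is trivial.
Each move may incur a loss.
We show that the cosets responsible for a loss allow labels to be added to the matroid of the last move, which creates slack there.
When the elements are suitably chosen and ordered, the losses are at most $\frac12,\frac14,\frac18,\dots$ times this slack, and so the slack covers all of them.

\paragraph{Related work.}
Zero-sum spanning trees were studied by F\"uredi and Kleitman~\cite{FK92} and by Schrijver and Seymour~\cite{SS91}.
Our proof borrows three ideas.
The contraction step in Lemma~\ref{lem:contract} goes back to~\cite{SS90} and is also used in~\cite{LOX26}.
Adjoining the complement of a sumset as a further summand, and then enlarging the summands as far as possible, is a standard device; see, e.g., Boothby, DeVos, and Montejano~\cite{BDM15}.
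For the base case of our induction, we adapt the ear-decomposition proof of the splitting theorem for product tensors by Lovitz and Petrov~\cite{LP23}.
Linear forms of Kneser's theorem were found earlier by Hou, Leung, and Xiang~\cite{HLX02} and by Mirandola and Z\'emor~\cite{MZ15}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:sumsets} treats sumsets, and Section~\ref{sec:contraction} proves the inequality for contractions.
Section~\ref{sec:main} derives Theorems~\ref{thm:main} and~\ref{thm:relative} together with two corollaries.
Section~\ref{sec:conclusion} closes with an open question.

\section{Preliminaries}\label{sec:prelim}

All groups are abelian, and we write $0$ also for the trivial subgroup.
From here until the end of Section~\ref{sec:contraction}, the group $\Gamma$ is finite.
Let $K$ be a subgroup.
A set $X\subseteq\Gamma$ is \emph{$K$-periodic} if $X+K=X$.
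We put
\[
\nu_K(X)\coloneqq|X|-|X/K|,\qquad \varphi_K(X)\coloneqq|\{Q\in\Gamma/K\mid Q\subseteq X\}|.
\]
Both $\nu_K(X)=\sum_{Q\in\Gamma/K}\max\{|X\cap Q|-1,0\}$ and $|X|-\varphi_K(X)=\sum_{Q\in\Gamma/K}\min\{|X\cap Q|,|K|-1\}$ are nondecreasing in $X$.
For a nonempty proper subset $T$ of $\Gamma$, we have
\begin{equation}\label{eq:complement}
\bigl(\Gamma\setminus(-T)\bigr)+T=\Gamma\setminus\stab(T),
\end{equation}
because $g$ is missing from the left-hand side exactly when $g-T\subseteq -T$.

Our matroid terminology follows~\cite{Oxley11}, and $\cl$ denotes closure.
We will use \emph{principal extensions}~\cite[Section~7.2]{Oxley11}: for a flat $F$ of a matroid $M$, one can add a new element $q$, without changing the rank, so that a set $Z\subseteq E(M)$ has $q$ in its closure if and only if $F\subseteq\cl_M(Z)$.

Every matroid below carries a labeling, always denoted by $\psi$, which is inherited by minors and direct sums.
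For a labeled matroid $M$ and a subgroup $K$, define
\[
D_K(M)\coloneqq\sum_{Q\in\Gamma/K}\rho(E_Q)-\rho(E),\qquad D(M)\coloneqq D_0(M),\qquad \nu_K(M)\coloneqq D(M)-D_K(M).
\]
These quantities are additive over direct sums and are not affected by loops.
Also, $\psi(M_1\oplus M_2)=\psi(M_1)+\psi(M_2)$.
For a nonempty set $A\subseteq\Gamma$, let $U(A)$ be the rank-one uniform matroid with one element of each label in $A$.
Then $\psi(U(A))=A$, $D_K(U(A))=|A/K|-1$, and $\nu_K(U(A))=\nu_K(A)$.

Let $e$ be a non-loop of $M$.
We say that a set of labels $X\subseteq\Gamma$ \emph{spans $e$ in $M$} if $e\in\cl_M(E_X)$, and we let
\[
A_M(e)\coloneqq\{g\in\Gamma\mid e\in\cl_M(E_g)\}.
\]
This set contains $\psi(e)$.
If $\{e,p\}$ is an independent set of size two, then $X$ spans $e$ in $M/p$ if and only if $e\in\cl_M(E_X\cup\{p\})$.

\begin{lemma}\label{lem:contract}
Let $e$ be a non-loop of a labeled matroid $M$.
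\begin{enumerate}[label={\upshape(\roman*)}]
\item For every subgroup $K$, we have $D_K(M/e)=D_K(M)+1-|\{Q\in\Gamma/K\mid Q\text{ spans }e\}|$.
\item If $X\subseteq\Gamma$ spans $e$ and $z\in\psi(M/e)$, then $X+z$ meets $\psi(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contracting $e$ lowers the rank of $E_Q$ by one if $Q$ spans $e$, and leaves it unchanged otherwise. This gives (i).
For (ii), let $B$ be a basis of $M/e$ with label $z$.
The hyperplane $\cl_M(B)$ does not contain $e$, so it misses some $x\in E_X$.
Then $B\cup\{x\}$ is a basis of $M$ with label in $X+z$.
\end{proof}

For a non-loop $p$, we define
\[
M^p\coloneqq(M/p)\oplus U(A_M(p)).
\]
By Lemma~\ref{lem:contract}, we have $D(M^p)=D(M)$ and $\psi(M^p)=A_M(p)+\psi(M/p)\subseteq\psi(M)$.
The set $\psi(M^p)$ contains the label of every basis of $M$ that contains $p$.

\section{Kneser's Theorem Relative to a Subgroup}\label{sec:sumsets}

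In this section, we prove Theorem~\ref{thm:relative} for sumsets in finite groups.
We apply the ear-decomposition argument of Lovitz and Petrov~\cite{LP23} to characters, starting from the characters that are trivial on $K$.

\begin{theorem}\label{thm:sumset}
Let $A,B\subseteq\Gamma$ be nonempty, and let $K$ be a subgroup with $K\cap\stab(A+B)=0$.
Then, $\nu_K(A+B)\ge\nu_K(A)+\nu_K(B)$.
\end{theorem}

\begin{proof}
Let $\widehat\Gamma$ be the group of complex characters of $\Gamma$, and for a subgroup $L$, let $L^\perp$ consist of the characters trivial on $L$.
For $X\subseteq\Gamma$ and $\Theta\subseteq\widehat\Gamma$, let $V_X(\Theta)\subseteq\C^X$ be the span of the restrictions $\chi|_X$ with $\chi\in\Theta$, and let $r_X(\Theta)$ be its dimension.
The space $V_X(L^\perp)$ consists of the functions on $X$ that are constant on each $L$-coset, so $r_X(L^\perp)=|X/L|$.
In particular, $\nu_K(X)=r_X(\widehat\Gamma)-r_X(K^\perp)$.

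Put $C\coloneqq A+B$.
The function $r_C$ is the rank function of a matroid on $\widehat\Gamma$, and multiplication by any character is an automorphism of this matroid.
Hence its connected components are the cosets of a subgroup of $\widehat\Gamma$, say $L^\perp$.
There are $|L|$ components, each of rank $|C/L|$, so $|C|=|L|\,|C/L|$.
Thus $C$ is $L$-periodic, and the assumption gives $K\cap L=0$.
Therefore $K^\perp L^\perp=\widehat\Gamma$, that is, $K^\perp$ meets every component.

It suffices to show that for every $\Theta$ with $K^\perp\subseteq\Theta\subsetneq\widehat\Gamma$, there is a nonempty $Z\subseteq\widehat\Gamma\setminus\Theta$ with
\begin{equation}\label{eq:ear}
r_C(\Theta\cup Z)-r_C(\Theta)\ \ge\ \bigl(r_A(\Theta\cup Z)-r_A(\Theta)\bigr)+\bigl(r_B(\Theta\cup Z)-r_B(\Theta)\bigr).
\end{equation}
Indeed, we can then enlarge $K^\perp$ to $\widehat\Gamma$ step by step and add up the inequalities.

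The set $\Theta$ is not a union of components, so $V_C(\Theta)\cap V_C(\widehat\Gamma\setminus\Theta)\ne\{0\}$.
Choose a minimal $Z\subseteq\widehat\Gamma\setminus\Theta$ such that $V_C(\Theta)\cap V_C(Z)$ contains a nonzero function $w=\sum_{\chi\in Z}c_\chi\chi|_C$.
By minimality, $Z$ is independent, every $c_\chi$ is nonzero, and the left-hand side of~\eqref{eq:ear} is at least $|Z|-1$.

For each $a\in A$, the function $b\mapsto w(a+b)$ on $B$ lies in $V_B(\Theta)\cap V_B(Z)$, and for some $a$ it is nonzero.
Hence
\[
r_B(\Theta\cup Z)-r_B(\Theta)\le r_B(Z)-1.
\]
For each $b\in B$, the function $a\mapsto w(a+b)$ on $A$ lies in $V_A(\Theta)$.
So the vector $(c_\chi\chi(b))_{\chi\in Z}$ lies in the kernel of the surjection $\C^Z\to V_A(\Theta\cup Z)/V_A(\Theta)$ given by $x\mapsto\sum_\chi x_\chi\chi|_A$.
As $b$ ranges over $B$, these vectors span a space of dimension $r_B(Z)$.
Hence
\[
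r_A(\Theta\cup Z)-r_A(\Theta)\le|Z|-r_B(Z).
\]
Adding the last two inequalities proves~\eqref{eq:ear}.
\end{proof}

\section{An Inequality for Single-Element Contractions}\label{sec:contraction}

For a subgroup $K$, we call a labeled matroid $M$ \emph{$K$-punctured} if $0\notin\psi(M)$ and $\psi(M)$ meets every nontrivial subgroup of $K$.
For a non-loop $e$, define
\[
\Phi_K(M,e)\coloneqq D_K(M/e)+\varphi_K(A_M(e))-|\Gamma/K|.
\]
By Lemma~\ref{lem:contract}(i), $\Phi_0(M,e)=D(M)+1-|\Gamma|$.
This does not depend on $e$, and we denote it by $\Phi_0(M)$.
In this section, we prove the following theorem.

\begin{theorem}\label{thm:contraction}
If $M$ is $K$-punctured, then $\Phi_K(M,e)\ge\Phi_0(M)$ for every non-loop $e$ of $M$.
\end{theorem}

No assumption is made on the stabilizer of $\psi(M/e)$, and it may well contain $K$.

\begin{example}\label{ex:pg}
Let $\Gamma=\Z_2^r$ with $r\ge2$, and let $M$ be the binary projective geometry on $\Gamma\setminus\{0\}$, each vector being its own label.
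Then $\psi(M)=\Gamma\setminus\{0\}$ has trivial stabilizer.
For every $e$, however, $\psi(M/e)=\Gamma\setminus\{0,e\}$ has stabilizer $K=\{0,e\}$.
Here $\Phi_K(M,e)=\Phi_0(M)=-r$, so Theorem~\ref{thm:contraction} holds with equality.
\end{example}

We write $\Delta_K(M,e)\coloneqq\Phi_K(M,e)-\Phi_0(M)$ for the slack in the theorem.
From the definitions,
\begin{equation}\label{eq:slack}
\Delta_K(M,e)=|\Gamma|-|\Gamma/K|-\nu_K(M/e)-\bigl(|A_M(e)|-\varphi_K(A_M(e))\bigr).
\end{equation}
We first record how adding elements reduces the slack.

\begin{lemma}\label{lem:extension}
Let $J$ be a subgroup, $u$ a non-loop of a labeled matroid $N$, and $N^+$ a labeled extension of $N$ of the same rank.
\begin{enumerate}[label={\upshape(\roman*)}]
\item We have $\Delta_J(N^+,u)\le\Delta_J(N,u)$.
\item Let $t$ be a non-loop of $N$, let $W\subseteq\Gamma$ be $J$-periodic, and put $Y\coloneqq W\setminus A_N(t)$.
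Suppose that $N^+$ is obtained by adding, for each $g\in Y$, one element with label $g$ parallel to $t$.
Then, $\Delta_J(N^+,u)\le\Delta_J(N,u)-\nu_J(Y)$.
\item In {\upshape(ii)}, suppose also that $J\ne0$ and that $t$ and $u$ lie in different components of $N$.
Then, $\Delta_J(N^+,u)\le\Delta_J(N,u)-|Y/J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If a new element with label $g$ raises the rank of $E_{g+J}$, then it also raises the rank of $E_g$.
Applying this to $N/u$, one element at a time, gives $\nu_J(N^+/u)\ge\nu_J(N/u)$.
Since $A_{N^+}(u)\supseteq A_N(u)$, the statement follows from~\eqref{eq:slack}.

(ii) Passing to $N^+$ raises $\Phi_0$ by $|Y|$.
Up to an additive constant that is the same for $N$ and $N^+$, the value $\Phi_J(N,u)$ is the sum over $R\in\Gamma/J$ of
\begin{equation}\label{eq:term}
\rho(E_R\cup\{u\})+\mathbf{1}[R\subseteq A_N(u)].
\end{equation}
This expression is unchanged if $R$ misses $Y$.
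If $R$ meets $Y$, its first term rises by one when $t\notin\cl_N(E_R\cup\{u\})$, and is unchanged otherwise.
Its second term rises only if $u\in\cl_N(E_g\cup\{t\})\setminus\cl_N(E_g)$ for some $g\in R$.
In that case $t\in\cl_N(E_g\cup\{u\})$, so the first term does not rise.
Thus $\Phi_J$ rises by at most $|Y/J|$.

(iii) Now the second term of~\eqref{eq:term} never rises.
For $R$ meeting $Y$, the first term rises only if $R$ misses $A_N(t)$, and then $|R\cap Y|=|J|\ge2$.
So each $J$-coset meeting $Y$ raises $\Phi_0$ by at least one more than it raises $\Phi_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Fix a decomposition $M=M_0\oplus U_1\oplus\dots\oplus U_k$, where $k\ge0$ and each $U_i$ is a rank-one uniform matroid.
We call $M_0$ the \emph{core} and denote its rank by $m$.
We use induction on the pair $(m,|K|)$ in lexicographic order, for all finite groups $\Gamma$ at once.
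The case $K=0$ is trivial, so let $K\ne0$.

Suppose first that $m=0$.
Let $A_i$ be the set of labels on $U_i$.
We may assume that $e$ lies in $U_k$, so that $A_M(e)=A_k$ and $T\coloneqq\psi(M/e)=A_1+\dots+A_{k-1}$, where the empty sum is $\{0\}$.
Since $0\notin\psi(M)$, the set $\psi(M)$ misses its own stabilizer, and therefore $K\cap\stab(\psi(M))=0$.
The stabilizer of each partial sum $A_1+\dots+A_i$ is contained in $\stab(\psi(M))$.
Repeated use of Theorem~\ref{thm:sumset} thus gives $\nu_K(M/e)=\sum_{i<k}\nu_K(A_i)\le\nu_K(T)$.
As $A_k$ and $-T$ are disjoint, every $K$-coset $Q$ satisfies
\[
\max\{|Q\cap(-T)|-1,0\}+\min\{|Q\cap A_k|,|K|-1\}\le|K|-1.
\]
Summing over $Q$ and using~\eqref{eq:slack}, we get $\Delta_K(M,e)\ge0$.

From now on, let $m\ge1$.
We will apply the induction hypothesis in quotient groups, in the following form.
Let $N$ be a labeled matroid with $\psi(N)=\Gamma\setminus H$ for a subgroup $H$.
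Let $J$ be a subgroup, and put $L\coloneqq J\cap H$.
With its labels reduced modulo $L$, the matroid $N$ is $(J/L)$-punctured.
Suppose that $N$ has a core of rank less than $m$, or that it has a core of rank $m$ and $|J/L|<|K|$.
Then every non-loop $t$ of $N$ satisfies
\begin{equation}\label{eq:ih}
D_J(N/t)+|\cF|-|\Gamma/J|\ \ge\ D_L(N)+1-|\Gamma/L|,
\end{equation}
where $\cF$ is the set of $J$-cosets $Q$ such that every $L$-coset in $Q$ spans $t$ in $N$.

\medskip\noindent\emph{Two reductions.}
We abbreviate $A_M(p)$ as $A(p)$.
Let $P$ be the set of non-loops of the core, and for $g\in\Gamma$, let $X_g\coloneqq\cl_{M_0}(E_g\cap E(M_0))$.
Thus $A(p)=\{g\mid p\in X_g\}$ for $p\in P$.

\begin{claim}\label{cl:saturation}
We may assume that the following hold.
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item For every non-loop $p$ of $M$, we have $A(p)=\Gamma\setminus(-\psi(M/p))$.
\item For every $h\in\Gamma$ such that $X_h$ has positive rank, there is $q\in P$ with $A(q)=\{g\mid X_g\supseteq X_h\}$.
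\end{enumerate}
\end{claim}

\begin{proof}
Consider all labeled matroids that have no basis with label $0$ and arise from $M$ by extending $M_0$ without changing its rank and adding parallel elements to the $U_i$.
They are $K$-punctured, and by Lemma~\ref{lem:extension}(i) it is enough to prove the theorem for any one of them.
Their values of $D$ are at most $|\Gamma|\rho(E)$, so we can choose one that maximizes $D$.

For each $h$ such that $X_h$ has positive rank, add an element with label $h$ to the core by principal extension on $X_h$.
The new element lies in the closure of the old elements with label $h$, so in any basis it can be exchanged for one of them.
Hence neither $D$ nor the set of basis labels changes, and neither do the inclusions among the flats $X_g$.
The resulting matroid, which we again call $M$, is a maximizer and satisfies (S2).

Let $p$ be a non-loop.
Lemma~\ref{lem:contract}(ii) gives $A(p)\subseteq\Gamma\setminus(-\psi(M/p))$.
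If some $g\notin A(p)$ had $-g\notin\psi(M/p)$, then adding an element with label $g$ parallel to $p$ would raise $D$ without creating a basis with label $0$.
This proves (S1).
\end{proof}

For a non-loop $p$, let $H_p\coloneqq\stab(A(p))=\stab(\psi(M/p))$.
By (S1) and~\eqref{eq:complement},
\begin{equation}\label{eq:split}
\psi(M^p)=\Gamma\setminus H_p.
\end{equation}
If $p\in P$, then $M^p$ has the core $M_0/p$ of rank $m-1$.
Put $T\coloneqq\psi(M/e)$.

\begin{claim}\label{cl:reduction}
We may assume that $T+J=T+K$ for every nontrivial subgroup $J$ of $K$, and that $K\subseteq H_e$ if $e\in P$.
\end{claim}

\begin{proof}
Otherwise, there is a subgroup $J\subseteq K$ with $T+J\ne T+K$, where $J\ne0$ or $e\in P$.
Let $L\coloneqq K\cap\stab(T+J)$.
Then $J\subseteq L\subsetneq K$ and $T+L=T+J\ne\Gamma$.
By (S1), the nonempty set $A'\coloneqq\Gamma\setminus(-(T+L))$ is the union of the $L$-cosets contained in $A(e)$.
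Let $N\coloneqq(M/e)\oplus U(A')$.
By~\eqref{eq:complement},
\[
\psi(N)=A'+T=A'+(T+L)=\Gamma\setminus\stab(T+L).
\]
If $e\in P$, then $N$ has a core of rank $m-1$.
Otherwise, it has a core of rank $m$, and $|K/L|<|K|$.
So we can apply~\eqref{eq:ih} to $N$, the subgroup $K$, and an element of $U(A')$.
This gives
\[
D_K(M/e)+\varphi_K(A')-|\Gamma/K|\ \ge\ D_L(M/e)+|A'/L|-|\Gamma/L|,
\]
that is, $\Phi_K(M,e)\ge\Phi_L(M,e)$.
As $M$ is $L$-punctured and $|L|<|K|$, induction gives $\Phi_L(M,e)\ge\Phi_0(M)$, and the theorem holds in this case.
\end{proof}

\noindent\emph{Moving from one element to another.}
We call $(t,J,p)$ a \emph{move} if $J$ is a subgroup of $K$, $p\in P$, $J\not\subseteq H_p$, and one of the following holds:
\begin{itemize}
\item $t\in P$ and $J\subseteq H_t$, or
\item $t=e\notin P$ and $J=K$.
\end{itemize}
In both cases $t$ and $p$ are distinct and not parallel: in the first case $H_t\ne H_p$, and in the second they lie in different summands.
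Put $L\coloneqq J\cap H_p$.
We say that a $J$-coset $Q$ is \emph{bad} for the move if
\begin{enumerate}[label=(B\arabic*)]
\item $Q\not\subseteq A(t)$,
\item every $L$-coset in $Q$ spans $t$ in $M/p$, and
\item $Q$ meets $A(p)$, or $Q$ does not span $p$ in $M/t$.
\end{enumerate}
Let $b(t,J,p)$ be the number of bad cosets.

\begin{claim}\label{cl:bad}
Let $Q$ be bad for a move $(t,J,p)$, and let $Y_Q\coloneqq Q\setminus A_{M^p}(t)$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item If $t\in P$, then $Q$ misses $A(t)$, and we have $Y_Q=Q$ or $Y_Q\supseteq Q\cap A(p)\ne\emptyset$.
\item If $t\notin P$, then $Y_Q=Q\cap(-T)\ne\emptyset$.
\end{enumerate}
In particular, a move with $J\cap H_p=0$ has no bad coset.
\end{claim}

\begin{proof}
(i) The set $A(t)$ is $J$-periodic, so $Q$ misses it by (B1).
Suppose that $g\in Q\setminus Y_Q$.
Then $t\in\cl(E_g\cup\{p\})\setminus\cl(E_g)$.
This implies $p\notin\cl(E_g)$, and so $Y_Q\supseteq Q\cap A(p)$.
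It also implies $p\in\cl(E_g\cup\{t\})$, so $Q$ spans $p$ in $M/t$.
By (B3), such a label $g$ can exist only if $Q$ meets $A(p)$.

(ii) As $t$ and $p$ lie in different summands, $A_{M^p}(t)=A(t)=\Gamma\setminus(-T)$.
Now use (B1).

Finally, if $J\cap H_p=0$, then (B2) says that $Y_Q$ is empty, which is impossible in both cases.
\end{proof}

\begin{claim}\label{cl:move}
Let $(t,J,p)$ be a move and $L\coloneqq J\cap H_p$. Then,
\[
\Phi_J(M,t)\ge\Phi_L(M,p)-b(t,J,p).
\]
Moreover, if $L=0$, then $\Delta_J(M,t)\ge\Delta_J(M^p,t)$.
\end{claim}

\begin{proof}
Let $\cF$ be the set of $J$-cosets satisfying (B2), and let $\cV$ be the set of $J$-cosets violating (B3).
Every $J$-coset that meets $A(p)$ spans $p$ in $M/t$, so exactly $|A(p)/J|+|\cV|$ cosets of $J$ span $p$ in $M/t$.
Since $M^p/t=(M/\{t,p\})\oplus U(A(p))$, Lemma~\ref{lem:contract}(i) applied to $M/t$ gives
\[
D_J(M^p/t)=D_J(M/t)-|\cV|.
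\]
Each member of $\cF$ is contained in $A(t)$, belongs to $\cV$, or is bad.
Hence $|\cF|\le\varphi_J(A(t))+|\cV|+b(t,J,p)$, and so
\begin{equation}\label{eq:compare}
\Phi_J(M,t)+b(t,J,p)\ \ge\ D_J(M^p/t)+|\cF|-|\Gamma/J|.
\end{equation}
By~\eqref{eq:split}, we can apply~\eqref{eq:ih} to $M^p$.
It shows that the right-hand side of~\eqref{eq:compare} is at least
\[
D_L(M^p)+1-|\Gamma/L|=D_L(M/p)+|A(p)/L|-|\Gamma/L|=\Phi_L(M,p),
\]
where the last equality holds because $A(p)$ is $L$-periodic.

If $L=0$, then $b(t,J,p)=0$ by Claim~\ref{cl:bad}, and the right-hand side of~\eqref{eq:compare} equals $\Phi_J(M^p,t)$.
Since $\Phi_0(M^p)=\Phi_0(M)$, the second statement follows.
\end{proof}

\noindent\emph{Choosing the moves.}
Every nontrivial subgroup $J$ of $K$ contains the label of some basis.
This basis has an element $p\in P$, and its label lies in $\psi(M^p)=\Gamma\setminus H_p$.
Therefore,
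\begin{equation}\label{eq:shrink}
\text{for every nontrivial subgroup $J$ of $K$, there is $p\in P$ with $|J\cap H_p|\le|J|/2$.}
\end{equation}
In particular, there are $p_1,\dots,p_s\in P$ with $K\cap H_{p_1}\cap\dots\cap H_{p_s}=0$.
Choose them so that $s$ is minimum and, subject to this, $\sum_{j=1}^s|A(p_j)|$ is minimum.
Note that $s\ge1$.
By~\eqref{eq:shrink}, a subgroup of $K$ of order $n$ can be made trivial by intersecting it with at most $\log_2 n$ subgroups $H_p$.
The minimality of $s$ thus gives
\begin{equation}\label{eq:size}
|K\cap H_{q_1}\cap\dots\cap H_{q_j}|\ge2^{s-j}\qquad\text{for all $0\le j\le s$ and $q_1,\dots,q_j\in P$.}
\end{equation}

We now order $p_1,\dots,p_s$ greedily.
Put $p_0\coloneqq e$ and $K_0\coloneqq K$.
Suppose that $p_1,\dots,p_i$ have been fixed, where $i<s$, and let $K_i\coloneqq K\cap H_{p_1}\cap\dots\cap H_{p_i}$.
Each of the $s-i$ remaining elements $p$ satisfies $K_i\not\subseteq H_p$, as otherwise it could be omitted.
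So $(p_i,K_i,p)$ is a move, where for $i=0$ we use Claim~\ref{cl:reduction}.
Let $p_{i+1}$ be a remaining element that minimizes $b(p_i,K_i,p)$, and let $b_i$ be the minimum.
We obtain a chain $K=K_0\supsetneq K_1\supsetneq\dots\supsetneq K_s=0$.

For the rest of the proof, we write
\[
J\coloneqq K_{s-1},\qquad u\coloneqq p_{s-1},\qquad p\coloneqq p_s,\qquad N\coloneqq M^p,\qquad \sigma\coloneqq\Delta_J(N,u).
\]
As $J\cap H_p=0$, the matroid $N$ is $J$-punctured by~\eqref{eq:split}, and so $\sigma\ge0$ by induction.
Apply the first statement of Claim~\ref{cl:move} to the moves $(p_i,K_i,p_{i+1})$ for $0\le i\le s-2$, and the second statement to the move $(u,J,p)$.
This yields
\begin{equation}\label{eq:chain}
\Delta_K(M,e)\ \ge\ \Delta_J(M,u)-\sum_{i=0}^{s-2}b_i\ \ge\ \sigma-\sum_{i=0}^{s-2}b_i.
\end{equation}
It remains to bound the losses $b_i$ in terms of $\sigma$.

\begin{claim}\label{cl:gain}
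For every $0\le i\le s-2$, we have $\sigma\ge2^{s-1-i}\,b_i$.
\end{claim}

\begin{proof}
Let $t\coloneqq p_i$ and $L\coloneqq K_i\cap H_p$.
In this proof, \emph{bad} refers to the move $(t,K_i,p)$.
By the greedy choice, there are at least $b_i$ bad cosets.
Let $W$ be their union, which is $J$-periodic as $J\subseteq K_i$.
The set $Y\coloneqq W\setminus A_N(t)$ is the disjoint union of the sets $Y_Q$ from Claim~\ref{cl:bad}.
Let $N^+$ be obtained from $N$ by adding, for each $g\in Y$, an element with label $g$ parallel to $t$.

We check that $0\notin\psi(N^+)$.
A basis that uses a new element has label $g+z$ with $g\in Y$ and $z\in\psi(N/t)$.
By (B2), the coset $g+L$ spans $t$ in $N$.
So $g+z+L$ meets $\psi(N)=\Gamma\setminus H_p$ by Lemma~\ref{lem:contract}(ii).
Since $L\subseteq H_p$, it follows that $g+z\ne0$.
Thus $N^+$ is $J$-punctured.
It has a core of rank $m-1$, so induction gives
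\begin{equation}\label{eq:plus}
\Delta_J(N^+,u)\ge0.
\end{equation}

Suppose first that $t\notin P$.
Then $i=0$, and $t$ and $u\in P$ lie in different components of $N$.
For a bad coset $Q$, the set $Y_Q=Q\cap(-T)$ is nonempty by Claim~\ref{cl:bad}(ii).
As $T+J=T+K$ by Claim~\ref{cl:reduction}, it meets every $J$-coset in $Q$, and there are $|K/J|\ge2^{s-1}$ of these.
Lemma~\ref{lem:extension}(iii) and~\eqref{eq:plus} now give $\sigma\ge|Y/J|\ge2^{s-1}b_0$.

Next, suppose that $t\in P$.
Lemma~\ref{lem:extension}(ii) and~\eqref{eq:plus} give $\sigma\ge\nu_J(Y)=\sum_{Q\text{ bad}}\nu_J(Y_Q)$.
So it suffices to show that $\nu_J(Y_Q)\ge2^{s-1-i}$ for every bad coset $Q$.
We treat the two cases of Claim~\ref{cl:bad}(i) separately.

\smallskip
(1)~Suppose that $Y_Q=Q$.
Since $J\ne0$, we get $\nu_J(Y_Q)\ge|K_i|/2\ge2^{s-1-i}$ from~\eqref{eq:size}.

\smallskip
(2)~Suppose that $Y_Q\supseteq Q\cap A(p)\ne\emptyset$.
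The set $Z\coloneqq Q\cap A(p)$ is $L$-periodic, so (B2) gives $t\in\cl(E_Z\cup\{p\})=\cl(E_Z)$.
On the other hand, $Q$ misses $A(t)$, so none of the flats $X_g$ with $g\in Z$ contains $t$.
Hence none of these flats contains all the others, and we can choose two distinct inclusionwise maximal ones among them, say $X_{h_1}$ and $X_{h_2}$ with $h_1,h_2\in Z$.

Both flats contain $p$.
By (S2), for $j=1,2$ there is $q_j\in P$ with $A(q_j)=\{g\mid X_g\supseteq X_{h_j}\}\subseteq A(p)$.
By the maximality of $X_{h_j}$,
\[
Z_j\coloneqq Q\cap A(q_j)=\{g\in Z\mid X_g=X_{h_j}\}.
\]
Thus $Z_1$ and $Z_2$ are disjoint nonempty subsets of $Z$, and in particular $A(q_j)\subsetneq A(p)$.
If $J\cap H_{q_j}$ were trivial, we could replace $p=p_s$ by $q_j$ and decrease $|A(p_1)|+\dots+|A(p_s)|$.
Hence $J\cap H_{q_j}\ne0$.

The set $Z_j$ is $(K_i\cap H_{q_j})$-periodic, so $|Z_j|\ge2^{s-1-i}$ by~\eqref{eq:size}.
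It is then also periodic under the nontrivial subgroup $J\cap H_{q_j}$ of $J$, so $|Z_j/J|\le|Z_j|/2$.
Therefore,
\[
\nu_J(Y_Q)\ \ge\ \nu_J(Z_1\cup Z_2)\ \ge\ \frac{|Z_1|+|Z_2|}{2}\ \ge\ 2^{s-1-i}.\qedhere
\]
\end{proof}

Combining~\eqref{eq:chain} with Claim~\ref{cl:gain}, we obtain
\[
\Delta_K(M,e)\ \ge\ \sigma\Biggl(1-\sum_{i=0}^{s-2}2^{-(s-1-i)}\Biggr)\ \ge\ 0.
\]
This completes the proof of Theorem~\ref{thm:contraction}.
\end{proof}

\section{Proof of the Schrijver--Seymour Conjecture}\label{sec:main}

We now allow $\Gamma$ to be an arbitrary abelian group and derive the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Put $T\coloneqq\psi(M)$, and suppose first that $\Gamma$ is finite.
If $T=\Gamma$, then $K=0$ and there is nothing to prove.
Otherwise, let $A\coloneqq\Gamma\setminus(-T)$ and $N\coloneqq M\oplus U(A)$.
By~\eqref{eq:complement}, $\psi(N)=\Gamma\setminus H$, so $N$ is $K$-punctured.
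Let $e$ be an element of $U(A)$.
Then $A_N(e)=A$, and $N/e$ differs from $M$ only by loops.
Since $\varphi_K(A)=|\Gamma/K|-|T/K|$, Theorem~\ref{thm:contraction} gives
\[
D_K(M)-|T/K|=\Phi_K(N,e)\ \ge\ \Phi_0(N)=D(M)-|T|,
\]
which is the required inequality.

For infinite $\Gamma$, we pass to a finite quotient.
Replace $\Gamma$ by the subgroup generated by the labels of the elements, and $K$ by its intersection with this subgroup.
This changes neither side of the inequality, and it does not change $H\subseteq T-T$.
Let $W$ be the finite set $\{\psi(x)\mid x\in E\}\cup(T+T-T)\cup H$.
As $\Gamma$ and $\Gamma/K$ are finitely generated, there is a positive integer $n$ such that the projection $\pi\colon\Gamma\to\Gamma/n\Gamma$ is injective on $W$ and the projection $\Gamma/K\to\Gamma/(K+n\Gamma)$ is injective on $W/K$.

Every element of $\stab(\pi(T))$ has the form $\pi(t-t')$ with $t,t'\in T$, and then $T+t-t'=T$ by injectivity on $W$.
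Hence $\stab(\pi(T))=\pi(H)$.
Injectivity on $W/K$ gives $\pi(H)\cap\pi(K)=0$.
Both sides of the inequality are unchanged when $\psi$ and $K$ are replaced by $\pi\circ\psi$ and $\pi(K)$, so the finite case applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reduce the labels modulo $H$.
The set of basis labels becomes $\psi(M)/H$, which has trivial stabilizer in $\Gamma/H$.
Theorem~\ref{thm:relative}, with the whole group $\Gamma/H$ in the role of $K$, gives
\[
|\psi(M)/H|-1\ge\sum_{Q\in\Gamma/H}\rho(E_Q)-\rho(E).
\]
Since $|\psi(M)|=|H|\,|\psi(M)/H|$, the theorem follows.
\end{proof}

We note two consequences.
The first is a rank condition under which every prescribed label can be attained.

\begin{corollary}
Let $\Gamma$ be finite, and suppose that $\sum_{Q\in\Gamma/L}\rho(E_Q)\ge\rho(E)+|\Gamma/L|-1$ for every proper subgroup $L$ of $\Gamma$.
Then, every element of $\Gamma$ is the label of a basis of $M$.
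\end{corollary}

\begin{proof}
If $\psi(M)\ne\Gamma$, then $H=\stab(\psi(M))$ is a proper subgroup.
Theorem~\ref{thm:main} then gives $|\psi(M)|\ge|H|\,|\Gamma/H|=|\Gamma|$, a contradiction.
\end{proof}

The second comes from duality.

\begin{corollary}\label{cor:cocircuit}
Let $M$ have rank $r$, and let $H\coloneqq\stab(\psi(M))$.
If no cocircuit of $M$ has all its labels in one $H$-coset, then $|\psi(M)|\ge|H|(r+1)$.
\end{corollary}

\begin{proof}
The set $\psi(M^*)$ is a translate of $-\psi(M)$, so it has the same size and stabilizer.
By assumption, $E_Q$ is independent in $M^*$ for every $Q\in\Gamma/H$.
The ranks of these sets in $M^*$ therefore add up to $|E|$, while $M^*$ has rank $|E|-r$.
Now apply Theorem~\ref{thm:main} to $M^*$.
\end{proof}

For a connected graph on $n$ vertices, Corollary~\ref{cor:cocircuit} says that the spanning trees have at least $n|H|$ different labels, unless the labels on some nonempty edge cut are all congruent modulo $H$.

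\section{Conclusion}\label{sec:conclusion}

We have proved Conjecture~\ref{conj:ss} for all matroids and all abelian groups, together with its refinement relative to a subgroup.
The natural next step is the inverse problem.
For a direct sum of two rank-one matroids, the cases of equality are described by Kemperman's structure theorem~\cite{Kemperman60}.
Equality also occurs for highly connected matroids.
In Example~\ref{ex:pg}, choose $r-1$ independent elements and add a parallel copy of each with label $0$.
The set of basis labels is still $\Gamma\setminus\{0\}$, and the bound in Theorem~\ref{thm:main} becomes exactly $2^r-1$.

\begin{question}
Is there a structure theorem, extending Kemperman's, for the labeled matroids that attain equality in Theorem~\ref{thm:main}?
\end{question}

\end{document}
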